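\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\kmed}{\textsc{$k$-Median}}
\newcommand{\kmeans}{\textsc{$k$-Means}}
\newcommand{\mkc}{\textsc{Max $k$-Coverage}}

\title{\bf Tight FPT Approximations for $k$-Median and $k$-Means\\
in Every Family of Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well \kmed{} and \kmeans, with given candidate centers, can be
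approximated in fixed-parameter time on an arbitrary family of metric spaces.
The answer depends on one invariant of the family, its \emph{shattering ratio}
$\rho\in[1,3]$. A single algorithm comes within any $\eps>0$ of the factors
$1+(\rho-1)/e$ and $1+(\rho^2-1)/e$, and these are optimal under the
Parameterized Inapproximability Hypothesis. General metrics have $\rho=3$, and a
family admits an approximation scheme exactly when $\rho=1$. All values in
between occur: for example, $\rho=\sqrt2$ for positive definite matrices and
$\rho=\sqrt3$ for Wasserstein spaces.
\end{abstract}

\section{Introduction}

What property of a metric space decides how well we can cluster in it? In the
\kmed{} problem we are given clients and candidate facilities in a metric space,
and must open $k$ facilities so that the total distance from the clients to the
open facilities is small. In \kmeans{} the distances are squared. Suppose that
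we are allowed FPT time, that is, $f(k)\,n^{O(1)}$.

Two kinds of answers are known. For general metrics, Cohen-Addad, Gupta, Kumar,
Lee and Li~\cite{CGKLL} obtained the factors $1+2/e+\eps$ and $1+8/e+\eps$,
together with matching conditional lower bounds. For Euclidean, doubling and
minor-free metrics, there are $(1+\eps)$-approximations~\cite{KSS,CL,ABB,BP}.
These results do not say where the boundary lies, or what happens in between.
Many spaces used for data, such as spaces of covariance matrices or of
probability distributions, belong to neither group.

\medskip\noindent\textbf{Our Results.}
We give the answer for all families of metric spaces at once. It is stated in
terms of the following multiplicative form of the fat-shattering
dimension~\cite{KS}.

\begin{definition}[Shattering ratio]\label{def:ratio}
Let $(X,d)$ be a metric space and let $\rho>1$. Points $x_1,\dots,x_m\in X$ with
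radii $r_1,\dots,r_m>0$ are \emph{$\rho$-shattered} if for every
$S\subseteq[m]$ there is a \emph{witness} $y_S\in X$ with
\[
 d(x_i,y_S)\le r_i \ \text{ for } i\in S,
 \qquad d(x_i,y_S)>\rho\, r_i \ \text{ for } i\notin S .
\]
Let $\dim_\rho(X)$ be the supremum of such $m$. The \emph{shattering ratio} of a
family $\M$ of metric spaces is
\[
 \rho(\M):=\inf\Big\{\rho>1:\ \sup_{X\in\M}\dim_\rho(X)<\infty\Big\}.
\]
\end{definition}

We always have $1\le\rho(\M)\le3$. An input is a rational distance matrix, and
distances in $\M$ may be irrational, so we must allow for rounding. Let $\M_\eta$
consist of the finite metric spaces that embed into some member of $\M$ with
distortion at most $1+\eta$. This includes all finite subspaces of members of
$\M$. Throughout, the cost of a client is the $p$-th power of its distance, for a
fixed integer $p\ge1$. Thus $p=1$ is \kmed{} and $p=2$ is \kmeans.

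\begin{theorem}[Classification]\label{thm:main}
Let $\M$ be any family of metric spaces, and put
\[
 \alpha(\M):=1+\frac{\rho(\M)^p-1}{e}.
\]
\begin{enumerate}
\item[(i)] For every $\eps>0$ there are $\eta>0$ and a randomized
$(\alpha(\M)+\eps)$-approximation algorithm on $\M_\eta$ that runs in time
$2^{O(k\log^2 (2k))}n^{O(1)}$.
\item[(ii)] Assume the Parameterized Inapproximability Hypothesis (PIH). For all
$\eps,\eta>0$, there is no FPT $(\alpha(\M)-\eps)$-approximation algorithm on
$\M_\eta$.
\end{enumerate}
\end{theorem}

In particular, under PIH, a family admits an FPT approximation scheme in this
sense if and only if $\rho(\M)=1$. The algorithm is the same for every family.
It reads only the distance matrix and needs no embedding.

\medskip\noindent\textbf{Particular Spaces.}
Theorem~\ref{thm:main} turns the search for a tight ratio into a question of
geometry, which often has a short answer.

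\begin{theorem}[Shattering ratios]\label{thm:values}
The following shattering ratios, and hence thresholds, are exact.
\begin{center}\normalfont\small
\begin{tabular}{lccc}
\toprule
Family & $\rho$ & \kmed & \kmeans\\
\midrule
All metrics & $3$ & $1+2/e$ & $1+8/e$\\
Euclidean distortion at most $K$, for $1\le K\le3$
  & $K$ & $1+(K-1)/e$ & $1+(K^2-1)/e$\\
Wasserstein spaces $W_2(\R^m)$, $m\ge1$
  & $\sqrt3$ & $1+(\sqrt3-1)/e$ & $1+2/e$\\
Ptolemaic metrics & $\sqrt3$ & $1+(\sqrt3-1)/e$ & $1+2/e$\\
Hadamard (complete CAT(0)) spaces
  & $\sqrt2$ & $1+(\sqrt2-1)/e$ & $1+1/e$\\
Positive definite matrices, affine-invariant metric
  & $\sqrt2$ & $1+(\sqrt2-1)/e$ & $1+1/e$\\
$L_q$, for fixed $1\le q<\infty$ & $1$ & $1$ & $1$\\
Bounded doubling dimension & $1$ & $1$ & $1$\\
Bounded VC dimension of balls & $1$ & $1$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
Matrices under the Schatten-$q$ norm have $\rho\ge2^{|1/2-1/q|}$. Unlike $L_q$,
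they therefore admit no FPT approximation scheme for $q\ne2$, under PIH.
\end{theorem}

\noindent\textbf{Scope.}
The lower bounds are conditional. The one in~\cite{CGKLL} assumes Gap-ETH, which
is contradicted by the recently announced subexponential algorithms for
3-SAT~\cite{ETH1,ETH2}. We use PIH instead. This is essentially the weakest
assumption possible, since W[1]-hardness of approximating \kmed{} within some
constant implies PIH~\cite{KLM}. We do not derive PIH from
$\mathrm{FPT}\ne\mathrm{W}[1]$. The lower bounds also use a separate set of
candidate facilities, so they do not settle the case in which every client is a
candidate. Finally, they concern inputs given by their distances. The matrices
and measures that realize our hard instances have exponential size.

\medskip\noindent\textbf{Roadmap:}
Section~\ref{sec:alg} proves part (i) of Theorem~\ref{thm:main}, and
Section~\ref{sec:hard} proves part (ii). Section~\ref{sec:values} proves
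Theorem~\ref{thm:values}. Two standard arguments are given in
Appendix~\ref{sec:omitted}.

\subsection{Our Techniques}

The algorithm of~\cite{CGKLL} has two halves. It first finds $k$ sets of
facilities such that any choice of one facility per set is a $3$-approximation.
It then uses submodular maximization to remove a $1-1/e$ fraction of the excess.
We keep the second half. The first half rests on the triangle inequality, and we
replace it by a tool from learning theory.

View a facility as a \emph{partial} classifier of pairs (client, radius). It
says ``near'' within the radius, says ``far'' beyond $\rho$ times the radius, and
is silent in between. Alon, Hanneke, Holzman and Moran~\cite{AHHM} showed that
partial classifiers of bounded VC dimension can be completed to only
quasi-polynomially many total ones. A coreset has about $\log n$ clients, and a
quantity that is quasi-polynomial in $\log n$ remains FPT when raised to the
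$k$-th power. We can therefore guess the completions of all $k$ optimal
facilities. This tells us the connection distance of every client up to a factor
of about $\rho$.

For hardness, we use Ramsey theory to extract a rigid pattern from large
shattered sets. It has only four distances, and it can encode any bipartite
graph. Such a pattern is all that the reduction of Guha and Khuller~\cite{GK}
from \mkc{} needs. The two halves meet because neither the completion nor the
extraction loses anything in $\rho$.

\subsection{Related Work}

Kumar, Sabharwal and Sen~\cite{KSS} gave FPT approximation schemes in Euclidean
space; for given candidate centers see Cohen-Addad and Li~\cite{CL}. Abbasi et
al.~\cite{ABB} obtained schemes for general norm objectives in all metrics of
bounded scatter dimension, and Bourneuf and Pilipczuk~\cite{BP} showed that
minor-free metrics are among these. These works give sufficient conditions for
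the ratio $1+\eps$. They already cover several of our examples with $\rho=1$.
Badanidiyuru, Kleinberg and Lee~\cite{BKL} gave an FPT scheme for \mkc{} under
bounded VC dimension, which is the set-system precursor of the case $\rho=1$.

In polynomial time, the factor $1+2/e+\eps$ for general metric \kmed{} has
recently been announced~\cite{OAI}. Theorem~\ref{thm:main} does not extend to
polynomial time: Euclidean \kmeans{} has $\rho=1$ but is APX-hard~\cite{ACKS}.

\subsection{Preliminaries}

An instance consists of a finite metric space $(V,d)$ with $n$ points, clients
$C\subseteq V$, facilities $\F\subseteq V$, and an integer $k\le|\F|$. We seek a
set $F\subseteq\F$ of size $k$ that minimizes
$\cost(F):=\sum_{j\in C}d(j,F)^p$. Hidden constants may depend on $p$. In
Theorem~\ref{thm:main}(i), the constant in the exponent of $2$ also depends on
$\M$ and $\eps$.

A map $\phi:V\to X$ has \emph{distortion at most $K$} if, for some $\lambda>0$,
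we have $\lambda d(u,v)\le d_X(\phi u,\phi v)\le K\lambda d(u,v)$ for all $u,v$.

We use PIH~\cite{LRSZ} in the following form. There is a constant $\gamma>0$ such
that no randomized algorithm, given a binary constraint satisfaction problem with
$k$ variables and size $n$, distinguishes in time $f(k)n^{O(1)}$ between
satisfiable instances and those in which every assignment violates at least a
$\gamma$ fraction of the constraints. Each pair of variables has at most one
constraint.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] In a $\rho$-shattered set, $r_l<2r_i/(\rho-1)$ and
$d(x_i,x_l)\le r_i+r_l$ for all $i\ne l$. Moreover,
$d(x_i,x_l)>(\rho-1)\max(r_i,r_l)$. In particular, $\dim_3(X)\le1$ for every $X$.
\item[(b)] If $V$ embeds into $X$ with distortion at most $K$, then
$\dim_{K\rho}(V)\le\dim_\rho(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The witness of $\{i,l\}$ gives $d(x_i,x_l)\le r_i+r_l$. The witness $y$ of
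$\{i\}$ gives
\[
 \rho r_l<d(x_l,y)\le d(x_i,x_l)+r_i\le r_l+2r_i .
\]
This proves the bound on $r_l$. Naming the indices so that $r_i\le r_l$, it also
proves the lower bound on $d(x_i,x_l)$. For $\rho=3$ and $m\ge2$ we would get
both $r_l<r_i$ and $r_i<r_l$.

(b) The image of a $K\rho$-shattered set is $\rho$-shattered, with radii
$K\lambda r_i$.
\end{proof}

\section{The Approximation Algorithm}\label{sec:alg}

We prove a statement about individual instances.

\begin{theorem}\label{thm:alg}
There is an algorithm that takes an instance and rationals $\rho\in(1,3]$ and
$\eps\in(0,1/2]$, and with probability at least $0.9$ returns a
$\big(1+(\rho^p-1)/e+O(\eps)\big)$-approximate solution. Its running time is
$2^{O(kD\log^2(kD/\eps))}\,n^{O(1)}$, where $D=\max\{1,\dim_\rho(V)\}$. The
algorithm does not need to know $D$.
\end{theorem}

\subsection{The Intuition}

Suppose that we could sort the facilities into a few groups, and give each group
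a \emph{ceiling} $u(j)$ for each client $j$, with two properties. No facility in
the group costs $j$ more than $u(j)$, and none costs $j$ much less than
$u(j)/\rho^p$. We would guess the groups of the $k$ optimal facilities. Any
choice of one facility per group would then cost at most the sum of the lowest
ceilings, which is about $\rho^p\,\OPT$. The amount saved below the ceilings is
submodular, so we could recover a $1-1/e$ fraction of the possible saving. The
main task is to build such groups.

\subsection{Client Reduction via Coresets}

We use the following standard fact~\cite{Chen,LS,FL}. A proof is in
Appendix~\ref{sec:omitted}.

\begin{lemma}[Coreset]\label{lem:coreset}
In polynomial time we can either find a solution of cost zero, or certify that
the optimum is positive and find a set $C'\subseteq C$ of
$N=O(\eps^{-2}k^2\log n)$ clients with weights $w_j>0$. In the second case, with
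probability at least $0.95$, every $F\subseteq\F$ of size $k$ satisfies
\[
 (1-\eps)\,\cost(F)\le\sum_{j\in C'}w_j\,d(j,F)^p\le(1+\eps)\,\cost(F).
\]
\end{lemma}

Assume from now on that we are in the second case and that these inequalities
hold. Write $c(j,f):=w_j\,d(j,f)^p$ and
$\cost'(F):=\sum_{j\in C'}\min_{f\in F}c(j,f)$. Let $\OPT'>0$ be the minimum of
$\cost'$ over sets of size $k$. It suffices to approximate $\OPT'$.

\subsection{Grouping the Facilities}

A \emph{partial concept} on a set $\Omega$ is a map $\pi:\Omega\to\{0,1,*\}$. A
list of partial concepts \emph{shatters} $I\subseteq\Omega$ if every pattern in
$\{0,1\}^I$ is the restriction of a concept in the list. A \emph{completion} of
$\pi$ is a map $\Omega\to\{0,1\}$ that agrees with $\pi$ wherever $\pi\ne*$. The
next lemma and its proof are from~\cite{AHHM}. We include the proof because we
need the running time.

\begin{lemma}[Completion]\label{lem:complete}
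Let $P$ be a list of at most $n$ partial concepts on a set $\Omega$ of size $M$.
Suppose that $P$ shatters no set of size more than $D$. In time
$(M+1)^D(nM)^{O(1)}$ we can find a completion of each concept in $P$, so that at
most $(M+1)^{D\log_2(M+1)}$ distinct completions are used.
\end{lemma}

\begin{proof}
For a sublist $Q$, let $s(Q)$ be the number of sets that it shatters. Then
$s(Q)\le(M+1)^D$, and $s(Q)\ge1$ if $Q$ is nonempty. Shattered sets are closed
under taking subsets, so we can list them in order of size within the stated
time. Let $Q_{x,v}:=\{\pi\in Q:\pi(x)=v\}$. We have
\begin{equation}\label{eq:split}
 s(Q_{x,0})+s(Q_{x,1})\le s(Q).
\end{equation}
Indeed, a set shattered by either sublist avoids $x$ and is shattered by $Q$. If
$I$ is shattered by both sublists, then $Q$ also shatters $I\cup\{x\}$.

To complete $\pi$, start with $Q=P$ and scan $\Omega$ in a fixed order. At $x$,
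let $v\in\{0,1\}$ maximize $s(Q_{x,v})$, breaking ties towards $0$. If
$\pi(x)=1-v$, call $x$ a \emph{mistake}, output $1-v$, and replace $Q$ by
$Q_{x,1-v}$. Otherwise output $v$ and keep $Q$.

The output is a completion of $\pi$. The list $Q$ always contains $\pi$, and by
\eqref{eq:split} each mistake at least halves $s(Q)$. So there are at most
$D\log_2(M+1)$ mistakes. The set of mistakes determines the whole run, and hence
the output.
\end{proof}

\begin{lemma}[Ceilings]\label{lem:ceil}
Given $B>0$, we can compute for every facility $f$ a function
$u_f:C'\to(0,\infty]$ such that for all $j\in C'$:
\begin{enumerate}
\item[(a)] $c(j,f)\le u_f(j)$;
\item[(b)] if $c(j,f)\le B$, then
$u_f(j)\le\rho^p\big((1+\eps)\,c(j,f)+\eps B/N\big)$.
\end{enumerate}
The number of distinct functions $u_f$ is at most
\[
 L:=2^{O(D(\log(k/\eps)+\log\log n)^2)},
\]
and the running time is $L\,n^{O(1)}$.
\end{lemma}

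\begin{proof}
Let $\Theta$ consist of the numbers $(1+\eps)^t\eps B/N$ for $t=0,1,\dots$, up to
the first one that is at least $B$. Put $\Omega:=C'\times\Theta$. Since
$|\Theta|=O(\eps^{-1}\log(N/\eps))$, we have
$\log|\Omega|=O(\log(k/\eps)+\log\log n)$. Each facility defines a partial
concept
\[
 \pi_f(j,\theta):=\begin{cases}
 1&\text{if } c(j,f)\le\theta,\\
 0&\text{if } c(j,f)>\rho^p\theta,\\
 *&\text{otherwise.}\end{cases}
\]
If these concepts shatter a set of pairs $(j,\theta)$, then the points $j$ with
radii $(\theta/w_j)^{1/p}$ are $\rho$-shattered in $V$. So
Lemma~\ref{lem:complete} applies with our value of $D$, and gives completions
$h_f$. Define
\[
 u_f(j):=\min\{\rho^p\theta:\ h_f(j,\theta)=1\},
\]
where the minimum of the empty set is $\infty$. This function depends only on
$h_f$, which gives the bound $L$.

If $h_f(j,\theta)=1$, then $\pi_f(j,\theta)\ne0$, and so
$c(j,f)\le\rho^p\theta$. This proves (a). If $c(j,f)\le B$, let $\theta$ be the
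least member of $\Theta$ with $\theta\ge c(j,f)$. Then $h_f(j,\theta)=1$ and
$\theta\le\max\{\eps B/N,\ (1+\eps)c(j,f)\}$. This proves (b).
\end{proof}

\subsection{Reduction to Submodular Maximization}

The algorithm does the following for each positive value $B$ among the numbers
$c(j,f)$.
\begin{enumerate}
\item Compute the ceilings of Lemma~\ref{lem:ceil}. Put facilities with the same
ceiling function into one group.
\item Go through all $k$-tuples of groups $(F_1,\dots,F_k)$, with repetitions
allowed. Let $u_1,\dots,u_k$ be their ceiling functions, and put
$b_j:=\min_i u_i(j)$. Skip the tuple if some $b_j$ is infinite.
\item Treat $F_1,\dots,F_k$ as disjoint copies. For a subset $S$ of their union,
define
\[
 \gain(S):=\sum_{j\in C'}\max\Big\{0,\ \max_{f\in S}\big(b_j-c(j,f)\big)\Big\},
\]
with $\gain(\emptyset)=0$. Approximately maximize $\gain(S)$ subject to
$|S\cap F_i|=1$ for all $i$.
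\end{enumerate}
It returns the set $S$ with the least $\cost'(S)$ among all those found, padded
to $k$ distinct facilities if necessary.

Each summand of $\gain$ is a maximum of nonnegative weights, so $\gain$ is
monotone and submodular. The constraint asks for a base of a partition matroid.
For Step~3 we use the algorithm of C\u{a}linescu, Chekuri, P\'al and
Vondr\'ak~\cite{CCPV}. It runs in polynomial time and, for any monotone
submodular function and any matroid, returns a base whose expected value is at
least $1-1/e$ times the maximum. We run it $O(1/\eps)$ times for each tuple.

\subsubsection{Approximation Ratio}

Let $F^\star=\{f_1^\star,\dots,f_k^\star\}$ attain $\OPT'$, and put
$c_j^\star:=\min_i c(j,f_i^\star)$. Consider the iteration in which
$B=\max_j c_j^\star$ and $F_i$ is the group of $f_i^\star$. Note that
$0<B\le\OPT'$.

\begin{claim}\label{clm:b}
$\sum_j b_j\le(1+2\eps)\,\rho^p\,\OPT'$. In particular, the tuple is not skipped.
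\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:ceil}(b) to $j$ and its nearest facility in $F^\star$. This
gives $b_j\le\rho^p((1+\eps)c_j^\star+\eps B/N)$. Now sum over the $N$ clients.
\end{proof}

\begin{claim}\label{clm:gain}
Every base $S$ satisfies $\cost'(S)=\sum_j b_j-\gain(S)$.
\end{claim}
\begin{proof}
The base contains a facility from the group that attains $b_j$. By
Lemma~\ref{lem:ceil}(a), $\min_{f\in S}c(j,f)\le b_j$. So the summand of $j$ in
$\gain(S)$ equals $b_j-\min_{f\in S}c(j,f)$.
\end{proof}

The set $F^\star$ is a base. By the two claims, one run of Step~3 gives
\begin{align*}
 \E[\cost'(S)]
 &\le\sum_j b_j-\Big(1-\frac1e\Big)\Big(\sum_j b_j-\OPT'\Big)\\
 &=\frac1e\sum_j b_j+\Big(1-\frac1e\Big)\OPT'
 \ \le\ \Big(1+\frac{\rho^p-1}{e}+O(\eps)\Big)\OPT'.
\end{align*}
By Markov's inequality, a run exceeds $1+\eps$ times this bound with probability
at most $1/(1+\eps)$. So the best of $O(1/\eps)$ runs is within that factor with
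probability at least $0.95$. Lemma~\ref{lem:coreset} transfers the guarantee to
the original instance.

\subsubsection{Putting It All Together}

There are at most $n^2$ values of $B$ and at most $L^k$ tuples for each. For a
constant $A$,
\[
 L^k\le2^{O(kD\log^2(k/\eps))}\cdot2^{AkD(\log\log n)^2}.
\]
If $AkD(\log\log n)^2\le\log_2 n$, the last factor is at most $n$. Otherwise
$\log\log n=O(\log(2kD))$, and the last factor is $2^{O(kD\log^2(2kD))}$. This
proves Theorem~\ref{thm:alg}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
If $\rho(\M)=3$, run the algorithm with $\rho=3$. Then $D=1$ by
Lemma~\ref{lem:basic}(a). Otherwise choose $\rho(\M)<\rho_0<\rho\le3$, with $\rho$
rational and sufficiently close to $\rho(\M)$. Put $\eta:=\rho/\rho_0-1$. By
Lemma~\ref{lem:basic}(b), every $V\in\M_\eta$ has
$\dim_\rho(V)\le\sup_{X\in\M}\dim_{\rho_0}(X)$, and this is a constant.
\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

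Shattering says only that some distances are small and others are large. For a
tight reduction we must know all the distances, so we first make them uniform.

\subsection{From Shattered Sets to Patterns}

Let $H$ be a bipartite graph with a left and a right side. Its pairs of distinct
vertices have four \emph{types}: edges, non-edges between the two sides, left
pairs, and right pairs. For a quadruple $\tau=(a,b,c,c')$ of positive reals, let
$d_{H,\tau}$ assign the distances $a,b,c,c'$ to these four types, in this order.

\begin{definition}[Pattern]
The quadruple $\tau$ is a \emph{pattern} of $\M$ if, for every finite bipartite
graph $H$ and every $\delta>0$, there are $X\in\M$, $\lambda>0$ and a map
$\phi:V(H)\to X$ with
$|\lambda\,d_X(\phi u,\phi v)-d_{H,\tau}(u,v)|\le\delta$ for all $u\ne v$.
\end{definition}

If $\tau$ is a pattern, then each $d_{H,\tau}$ is a limit of pseudometrics and is
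positive on distinct pairs. Hence it is a metric.

We use the theorem of Ne\v{s}et\v{r}il and R\"odl~\cite{NR} and of Abramson and
Harrington~\cite{AH}: the finite linearly ordered structures in a finite
relational language form a Ramsey class. Regard $H$ as a structure with an
adjacency relation, a predicate for the left side, and an order in which the left
side comes first. Applying the theorem once for each of the four types gives the
following statement.

\begin{theorem}[\cite{NR,AH}]\label{thm:ramsey}
For every finite bipartite graph $H$ and every integer $q$, there is a finite
bipartite graph $G$ with this property. Whenever the pairs of vertices of $G$ are
colored with $q$ colors, $G$ has an induced copy of $H$, with sides preserved, in
which the color of a pair depends only on its type.
\end{theorem}

This use of Ramsey's theorem is modeled on the construction of indiscernibles in
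model theory.

\begin{lemma}[Extraction]\label{lem:pattern}
If $1<\rho<\rho(\M)$, then $\M$ has a pattern $(a,b,c,c')$ with $b\ge\rho a$.
\end{lemma}

\begin{proof}
Put $\Lambda:=2/(\rho-1)$. For $t\ge3$, let $H_t$ be the disjoint union of all
bipartite graphs with at most $t$ vertices. Split $[0,6\Lambda]$ into intervals
of length at most $1/t$. Let $G$ be given by Theorem~\ref{thm:ramsey} for $H_t$,
with one color per interval.

Since $\rho<\rho(\M)$, some $X\in\M$ has a $\rho$-shattered set whose size is the
number of left vertices of $G$ plus one. Map the left vertices to distinct points
of this set, and let $x_0$ be the remaining point. Map each right vertex to the
witness of the set formed by its neighbors and $x_0$.

Rescale so that the least radius is $1$. By Lemma~\ref{lem:basic}(a), all radii
lie in $[1,\Lambda]$, and the shattered points are at mutual distances in
$[\rho-1,2\Lambda]$. Each chosen witness is within $\Lambda$ of $x_0$. So all
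distances between images lie in $[0,6\Lambda]$.

Color each pair of vertices of $G$ by an interval that contains the distance
between their images. Theorem~\ref{thm:ramsey} gives a copy of $H_t$ and a
quadruple $\tau_t=(a_t,b_t,c_t,c'_t)\in[0,6\Lambda]^4$ that describes all
distances in the copy to within $1/t$. We now bound its entries, using small
configurations that occur in $H_t$.
\begin{itemize}
\item Two left vertices are at distance at least $\rho-1$, so
$c_t\ge\rho-1-1/t$.
\item Some two left vertices have a common neighbor, so $2a_t\ge c_t-3/t$.
\item Some left vertex has both a neighbor and a non-neighbor on the right. Its
distance to the first is at most its radius, and its distance to the second
exceeds $\rho$ times its radius. So $b_t+1/t\ge\rho(a_t-1/t)$.
\item The same three vertices give $c'_t\ge b_t-a_t-3/t$.
\end{itemize}
Let $\tau$ be the limit of a convergent subsequence of the $\tau_t$. The four
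bounds show that $b\ge\rho a$ and that all entries of $\tau$ are positive. Every
$H$ is an induced subgraph of $H_t$ for large $t$, so $\tau$ is a pattern.
\end{proof}

\subsection{Hardness of Clustering from \mkc}

In \mkc{} we choose $k$ sets from a given family so as to cover as many elements
as possible. The following consequence of PIH is known; see~\cite{CGKLL,Man,KLM}.
We recall the argument in Appendix~\ref{sec:omitted}.

\begin{theorem}\label{thm:cover}
Assume PIH and let $\delta>0$. No FPT algorithm distinguishes instances of \mkc{}
in which some $k$ sets cover all elements from instances in which every $k$ sets
cover at most a $1-1/e+\delta$ fraction of them.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
There is nothing to prove if $\rho(\M)=1$. Otherwise fix $1<\rho<\rho(\M)$ and
take a pattern $\tau=(a,b,c,c')$ from Lemma~\ref{lem:pattern}. For a small
$\zeta>0$, increase each entry by an amount in $[2\zeta,3\zeta]$ so that it
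becomes rational. Call the result $\bar\tau=(\bar a,\bar b,\bar c,\bar c')$.
This change preserves all triangle inequalities. If $\zeta$ is small enough, then
$d_{H,\bar\tau}\in\M_\eta$ for every $H$, by the definition of a pattern. The
ratio $\bar b/\bar a$ exceeds $1$ and tends to $b/a\ge\rho$ as $\zeta\to0$. These
four rationals are fixed constants. The reduction does not have to find an
embedding into a member of $\M$.

Given an instance of \mkc, let $H$ be its incidence graph. The elements are the
clients, the sets are the facilities, and the metric is $d_{H,\bar\tau}$. A
covered client pays $\bar a^p$ and an uncovered client pays $\bar b^p$. In the
first case of Theorem~\ref{thm:cover}, the optimum is $|C|\,\bar a^p$. In the
second case it is at least
\[
 |C|\,\bar a^p\Big(1+\Big(\frac1e-\delta\Big)
 \big((\bar b/\bar a)^p-1\big)\Big).
\]
If $\rho$ is close enough to $\rho(\M)$, and $\zeta$ and $\delta$ are small
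enough, the ratio of these two values exceeds $\alpha(\M)-\eps$. An FPT
$(\alpha(\M)-\eps)$-approximation would then distinguish the two cases.
\end{proof}

\section{Computing the Shattering Ratio}\label{sec:values}

We now prove Theorem~\ref{thm:values}. For a lower bound on $\rho(\M)$, we
exhibit large shattered sets. A pattern $(a,b,c,c')$ with $b>a$ supplies these
for every $\rho<b/a$: take $H$ to be the incidence graph between a large set and
all its subsets. For an upper bound, Lemma~\ref{lem:pattern} says that it
suffices to bound $b/a$ over all patterns with $b>a$. We are free to choose the
graph $H$ that makes this easiest.

\subsection{Families with Ratio One}

\emph{Doubling metrics.} By Lemma~\ref{lem:basic}(a), the aspect ratio of a
$\rho$-shattered set is bounded in terms of $\rho$. Its size is therefore bounded
in terms of $\rho$ and the doubling dimension.

\emph{Bounded VC dimension.} Suppose that $2^t$ points are $\rho$-shattered.
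Index them by the subsets $T\subseteq[t]$. For $i\in[t]$, let $y_i$ be the
witness of $\{T:i\in T\}$. The ball with index $T$ contains $y_i$ exactly when
$i\in T$. So balls shatter $y_1,\dots,y_t$, and $t$ is at most their VC
dimension.

\emph{The spaces $L_q$.} Krivine and Maurey~\cite{KM} showed that every $L_q$
space with $1\le q<\infty$ is \emph{stable}: for bounded sequences $(x_i)$ and
$(y_l)$, the two iterated limits of $\|x_i-y_l\|$ are equal whenever both exist.
Suppose that $L_q$ had a pattern with $a<b$. Realize the finite graphs in which
left vertex $i$ is adjacent to right vertex $l$ exactly when $i\le l$, with
errors tending to zero and with $x_1=0$. Pass to an ultrapower, which is again an
$L_q$ space. We obtain bounded sequences with $\|x_i-y_l\|=a$ for $i\le l$ and
$\|x_i-y_l\|=b$ for $i>l$. This contradicts stability.

\subsection{Bounded Distortion and Ptolemaic Metrics}

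Let $1\le K\le3$. Since Hilbert space has ratio $1$, Lemma~\ref{lem:basic}(b)
shows that metrics of Euclidean distortion at most $K$ have ratio at most $K$.
For the lower bound, put $c:=\max\{1,K-1\}$ and $\tau:=(1,K,c,c)$. Each
$d_{H,\tau}$ is a metric, because $c\le2$ and $K\le1+c$. Its distances lie in
$[1,K]$, so it embeds into a regular simplex with distortion at most $K$. The
case $K=3$, together with Lemma~\ref{lem:basic}(a), also settles the family of
all metrics.

A metric is \emph{Ptolemaic} if
$d(x,y)\,d(u,v)\le d(x,u)\,d(y,v)+d(x,v)\,d(y,u)$ for all $x,y,u,v$. This
inequality survives scaling and limits, so $d_{H,\tau}$ satisfies it for every
pattern $\tau$. Taking $H=K_{2,2}$ gives $cc'\le2a^2$. Taking $H$ to be two
disjoint edges gives $b^2\le cc'+a^2$. Hence $b\le\sqrt3\,a$.

Conversely, let $\tau=(1,\sqrt3,\sqrt2,\sqrt2)$. Then $d_{H,\tau}$ is a metric,
and we check the three products of opposite distances among four points. With two
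points on each side, one product is $2$ and the others lie in $[1,3]$. With three
points on one side, all lie in $[\sqrt2,\sqrt6]$. With four on one side, they are
equal. In every case each product is at most the sum of the other two.

\subsection{Hadamard Spaces and Matrices}

In a Hadamard space, any points $x_1,\dots,x_m$ have a barycenter $z$ such that
\begin{equation}\label{eq:var}
 d(y,z)^2+\frac1m\sum_i d(z,x_i)^2\le\frac1m\sum_i d(y,x_i)^2
 \quad\text{for all } y;
\end{equation}
see~\cite[Section~4]{Sturm}. Given a pattern, let $H$ be $K_{m,m}$ minus the
perfect matching $\{x_iy_i\}$, and realize it with error $\delta$. Choose $i$ that
minimizes $d(z,x_i)$. Applying \eqref{eq:var} with $y=y_i$ gives
\[
 (b-\delta)^2\le2\,d(y_i,z)^2+2\,d(z,x_i)^2
 \le\frac2m\big((m-1)(a+\delta)^2+(b+\delta)^2\big).
\]
Letting $\delta\to0$ and $m\to\infty$ yields $b\le\sqrt2\,a$.

The positive definite matrices of a given order form a Hadamard space under the
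affine-invariant metric $d(A,A')^2=\sum_i\ln^2\lambda_i(A^{-1}A')$,
where the $\lambda_i$ are eigenvalues~\cite{Bhatia}. It remains to show that
these spaces have ratio at least $\sqrt2$. Let $X_i$ and $Z_i$ be the Pauli
matrices acting on qubit $i\in\{0,1,\dots,m\}$. They have order $s=2^{m+1}$. Put
\[
 U_i:=Z_i\quad(i\in[m]),\qquad
 V_S:=X_0\prod_{i\in[m]\setminus S}X_i\quad(S\subseteq[m]).
\]
These are real symmetric matrices that square to the identity, and $U_iV_S$ has
trace zero. They commute if $i\in S$ and anticommute otherwise. For $t>0$,
consider the points $e^{tU_i}$ and $e^{tV_S}$.

If $U$ and $V$ commute, the distance is $t\|U-V\|_F=t\sqrt{2s}$. If they
anticommute, put $Q:=e^{-tU}e^{tV}$. Expanding $e^{tU}=(\cosh t)I+(\sinh t)U$,
and likewise for $V$, gives $Q+Q^{-1}=2(\cosh^2t)I$. So every eigenvalue of $Q$
is $e^{\pm\theta}$, where $\cosh\theta=\cosh^2t$, and the distance is
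$\theta\sqrt s$. Since $\theta\ge2t-\ln4$, the $m$ points $e^{tU_i}$ are
$\rho$-shattered for any $\rho<\sqrt2$ once $t$ is large.

The same matrices handle the Schatten-$q$ norm. In the commuting case, half of
the singular values of $U-V$ equal $2$ and the rest are $0$. In the anticommuting
case, all of them equal $\sqrt2$. The two distances are $2(s/2)^{1/q}$ and
$\sqrt2\,s^{1/q}$, and their ratio is $2^{1/2-1/q}$. Whichever is smaller can
serve as the radius, after complementing $S$ if necessary. Hence
$\rho\ge2^{|1/2-1/q|}$.

\subsection{Wasserstein Spaces}

The space $W_2(\R^m)$ consists of the probability measures on $\R^m$ with finite
second moment. The squared distance between two measures is the minimum of
$\E\|x-y\|^2$ over their couplings.

For the upper bound we use a Markov type argument~\cite{Ball}, as Zolotov did for
these spaces~\cite{Zol}. Let $H$ be a $\Delta$-regular bipartite graph without
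$4$-cycles, such as the incidence graph of a projective plane. Realize a pattern
on $H$ with error $\delta$ by measures $\mu_v$, and fix an optimal coupling for
each edge. Define a Markov chain $(v_t,x_t)$ as follows. The vertex $v_0$ is
uniform and $x_0\sim\mu_{v_0}$. The vertex $v_{t+1}$ is a uniform neighbor of
$v_t$, and $x_{t+1}$ is drawn from the coupling on this edge, conditioned on
$x_t$.

This chain is stationary and reversible. Since $1-\lambda^3\le3(1-\lambda)$ on
$[-1,1]$, the spectral theorem applied to each coordinate gives
\[
 \E\|x_0-x_3\|^2\le3\,\E\|x_0-x_1\|^2\le3(a+\delta)^2.
\]
With probability $(1-1/\Delta)^2$, the walk $v_0,\dots,v_3$ does not backtrack.
Its ends are then on opposite sides and are not adjacent. Given the walk,
$(x_0,x_3)$ is a coupling of $\mu_{v_0}$ and $\mu_{v_3}$. Therefore
$(1-1/\Delta)^2(b-\delta)^2\le3(a+\delta)^2$. Letting $\delta\to0$ and
$\Delta\to\infty$ gives $b\le\sqrt3\,a$.

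The lower bound follows from the snowflake universality theorem of Andoni, Naor
and Neiman~\cite{ANN}, but a direct construction is short. Let $H$ be a connected
graph with edge set $E$ and a root $o$. Let $\mu_v$ be uniform on the indicator
vectors in $\R^E$ of the edge sets whose set of odd-degree vertices is
$\{o\}\triangle\{v\}$. Taking the symmetric difference with a shortest $u$--$v$
path couples $\mu_u$ with $\mu_v$. Conversely, any two edge sets in these two
supports differ in a set that contains a $u$--$v$ path. So the distance between
$\mu_u$ and $\mu_v$ is exactly the square root of the graph distance.

Take $H$ to be the incidence graph between $\{0,\dots,m\}$ and its subsets that
contain $0$. An element is at distance $1$ from the sets that contain it, and at
distance $\sqrt3$ from the other sets. So the elements $1,\dots,m$ are
$\rho$-shattered for every $\rho<\sqrt3$. This completes the proof of
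Theorem~\ref{thm:values}.

\appendix
\section{Omitted Proofs}\label{sec:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:coreset}]
This is sensitivity sampling~\cite{LS}. Compute a $\beta$-approximate solution
$A$ by local search~\cite{GT}, where $\beta$ depends only on $p$. If
$\cost(A)=0$, return $A$. Otherwise the optimum is positive. Partition the
clients into clusters $C_a$, $a\in A$, according to their nearest facility in
$A$. Let $m_a$ be the mean of $d(j,a)^p$ over $j\in C_a$.

For $j,j'\in C_a$ and any solution $F$, we have
$d(j,F)\le d(j,a)+d(a,j')+d(j',F)$. Take $p$-th powers, average over $j'$, and use
$\cost(A)\le\beta\,\cost(F)$. This gives $d(j,F)^p\le\sigma_j\,\cost(F)$, where
\[
 \sigma_j:=3^{p-1}\Big(\beta\,\frac{d(j,a)^p+m_a}{\cost(A)}+\frac1{|C_a|}\Big),
 \qquad \sigma:=\sum_j\sigma_j\le3^{p-1}(2\beta+k).
\]
Draw $t$ independent clients, choosing $j$ with probability $\sigma_j/\sigma$,
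and give each draw the weight $\sigma/(t\sigma_j)$. For fixed $F$, the variable
$d(j,F)^p/(\sigma_j\cost(F))$ lies in $[0,1]$ and has mean $1/\sigma$. By the
Chernoff bound, the guarantee fails for $F$ with probability at most
$2\exp(-\eps^2t/(3\sigma))$. There are at most $n^k$ sets $F$, so
$t=O(\eps^{-2}k^2\log n)$ suffices. Finally, merge repeated draws by adding their
weights.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
A \textsc{Label Cover} instance is a bipartite multigraph on $U\cup W$, with
alphabets $\Sigma_U,\Sigma_W$ and a map $\Sigma_U\to\Sigma_W$ on each edge. Its
\emph{value} is the largest fraction of edges on which a labeling agrees with the
map.

We use the version of Feige's reduction~\cite{Feige} proved in
\cite[Reduction~\#2]{CGKLL}. For each $\delta>0$ there are $s>0$ and an integer
$t$ with the following property. An instance in which all vertices of $U$ have
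the same degree, and all vertices of $W$ have degree at most $\Delta$, can be
turned efficiently into an instance of \mkc. The new instance has parameter
$t|U|$, has $t|U||\Sigma_U|$ sets, and has at most $|W|\Delta^tt^{|\Sigma_W|}$
weighted elements. If the value is $1$, all elements can be covered. If the value
is less than $s$, at most a $1-1/e+\delta$ fraction of the weight can be covered.
The weights are proportional to $\deg(w)^{1-t}$ for $w\in W$. When $\Delta$ is
bounded in terms of the parameter, they can be removed in FPT time by duplicating
elements.

Start with an instance from PIH, in which we may assume that each constraint has
a satisfying pair. Let $U$ be its constraints, labeled by their satisfying pairs,
and let $W$ be its variables. Join each constraint to its two variables. The
value is either $1$ or at most $1-\gamma/2$. By the parallel repetition theorem
for projection games~\cite{Rao}, a constant number of repetitions lowers the
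second value to at most $s^2/4$, independently of the alphabets.

It remains to make $\Sigma_W$ of constant size. Let $q:=\lceil4/s^2\rceil$. Take
a polynomial-size family of hash functions $h:\Sigma_W\to[q]$ in which any two
distinct labels collide with probability at most $1/q$. Replace each $w\in W$ by
copies $(w,h)$, and compose the maps on the edges of $(w,h)$ with $h$. Value $1$
is preserved.

For soundness, fix a labeling of $U$. Let $\nu_w$ be the distribution of the
label sent to $w$ along a random incident edge. The best label for $(w,h)$
satisfies a fraction of its edges that is at most the square root of the
collision probability of $h(\nu_w)$. On average over $h$, that collision
probability is at most $\max_\ell\nu_w(\ell)+1/q$. The degree-weighted average of
$\max_\ell\nu_w(\ell)$ is at most $s^2/4$. By concavity, the new value is at most
$\sqrt{s^2/4+1/q}<s$.

The vertices of $U$ still have equal degrees. Both $|U|$ and $\Delta$ are bounded
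by a function of $k$, and $|W|$ and $|\Sigma_U|$ are polynomial in the input
size. So the composed reduction is an FPT reduction.
\end{proof}

\end{document}
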